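\documentclass{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{lem}{Lemma}[section]
\newtheorem{de}[lem]{Definition}
\newtheorem{tw}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}
\newtheorem*{gtw}{Main Theorem}

\newcommand{\lk}{\operatorname{lk}}
\newcommand{\vcd}{\operatorname{vcd}}
\newcommand{\ov}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\rem}{\noindent{\bf Remark. }}

\begin{document}

\title[Hyperbolic Coxeter groups with minimal singularities]{A construction of hyperbolic Coxeter groups with minimal singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension we construct Gromov hyperbolic right-angled Coxeter groups whose nerves are manifolds outside a set of codimension five. Every hyperbolic right-angled Coxeter group is a special subgroup of such a group. We also show that codimension five is optimal in large dimensions, among all hyperbolic Coxeter groups.
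\end{abstract}

\maketitle

\section{Introduction}
\label{intro}

Vinberg \cite{V} proved that real hyperbolic spaces of large dimension admit no cocompact reflection groups, and Moussong \cite{M} conjectured that the virtual cohomological dimension of Gromov hyperbolic Coxeter groups is bounded as well. Januszkiewicz--\'Swi\k{a}tkowski \cite{JS1} showed that the answer depends on the singularities one allows. For virtual Poincar\'e duality groups there is a bound. On the other hand, there are hyperbolic right-angled Coxeter groups of every dimension whose nerves are pseudomanifolds.

The pseudomanifolds of \cite{JS1,JS2} are singular along every simplex of codimension three. Indeed, the corresponding groups are systolic, and by \cite{JS3} this excludes links that are $2$-spheres. Osajda \cite{O} found the first non-systolic examples in high dimensions. His main theorem takes a finite $5$-large (flag no-square) complex $X$ with $H^n(X)\neq 0$ and produces a finite $5$-large complex $X'\supseteq X$ with $H^{n+1}(X')\neq 0$. There $X'$ is the thickening of a cubical complex. Its dimension is exponential in $\dim X$, and it is far from being a pseudomanifold. The recent constructions of \cite{L+} and \cite{LMZ} are based on thickenings and on $7$-large complexes, respectively.

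In this paper we determine how singular the nerve of a high dimensional hyperbolic Coxeter group has to be. We call an $n$-pseudomanifold \emph{nonsingular in codimension $c$} if the links of all its nonempty simplices of codimension at most $c$ are PL spheres, that is, if it is a PL manifold outside its $(n-c-1)$-skeleton.

\begin{gtw}[cf. Theorems \ref{maint} and \ref{bound}]
\mbox{}
\begin{enumerate}
\item Let $X$ be a nonempty finite $5$-large simplicial complex and let $n\geq \dim X+2$. Then $X$ is a full subcomplex of a $5$-large orientable $n$-pseudomanifold $X'$ that is nonsingular in codimension $4$. The right-angled Coxeter group with nerve $X'$ is Gromov hyperbolic and has virtual cohomological dimension exactly $n+1$.
\item There is a constant $n_0$ such that, for $n>n_0$, no $n$-pseudomanifold that is nonsingular in codimension $5$ is the nerve of a Gromov hyperbolic Coxeter group, right-angled or not.
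\end{enumerate}
\end{gtw}

Thus Moussong's conjecture is true for nerves nonsingular in codimension $5$ and false for nerves nonsingular in codimension $4$. To our knowledge, examples in all dimensions were not known before even with nonsingularity in codimension $3$. The range $n\geq\dim X+2$ in (1) is also optimal; see Section \ref{range}. For right-angled groups, (2) follows from the known fact that the $4$-sphere has no $5$-large triangulation \cite{JS1,PS}. For general Coxeter groups, (2) is a local version of the bounds in \cite{V,JS1}: nothing is assumed about the homology of the nerve, or of its links of dimension above four.

The complex $X'$ is obtained in three steps.

\medskip
{\bf The basic construction.}
\medskip

\noindent
{\bf Step 1.} Find a finite $5$-large quotient $Q$ of the $n$-dimensional regular complex $\{3,\ldots,3,5\}$. Its links of dimensions $1$, $2$ and $3$ are the boundaries of the pentagon, the icosahedron and the $600$-cell.
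\medskip

\noindent
{\bf Step 2.} Delete from $Q$ the vertices of one $n$-simplex $\Delta$. What remains contains subcomplexes $B_I$, for $I\subseteq\Delta$, that fit together like the faces of $\Delta$. We call them \emph{blocks}.
\medskip

\noindent
{\bf Step 3.} Embed $X$ in an $n$-pseudomanifold $K$ that is nonsingular in codimension $4$ but need not be $5$-large. Subdivide $K$ away from $X$, and replace the simplices disjoint from $X$ by blocks.
\medskip

Step 1 is an iterated Dehn filling. It relies on Wise's Malnormal Special Quotient Theorem \cite{W,AGM} and on a theorem of Groves--Manning, and follows the scheme of \cite[Theorem F]{GM}. The idea of Step 2 comes from low dimensions: the blocks of dimensions two and three are the subdivided triangle of Dranishnikov \cite{Dr} and the subdivided tetrahedron of Przytycki--\'Swi\k{a}tkowski \cite{PS}. The replacement in Step 3 is a relative form of the Williams functor; see \cite{DJ}. It applies to any finite complex $K$, and extends the procedures of \cite{Dr,PS} to all dimensions (Theorem \ref{hyp}). In particular, the inductive step $X\mapsto X'$ of \cite{O} can be carried out with $\dim X'=\dim X+1$ and with arbitrary coefficients (Corollary \ref{step}).

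Section \ref{pre} collects the preliminaries and states the results we quote. Step 1 occupies Section \ref{quot}, and Steps 2 and 3 occupy Section \ref{basic}. In Section \ref{opt} we prove part (2) of Main Theorem. Section \ref{final} contains some remarks.

\section{Preliminaries}
\label{pre}

\subsection{Simplicial complexes}

We identify a simplex with its set of vertices and allow the empty simplex. The complex without vertices is called \emph{empty} and counts as the sphere of dimension $-1$. We write $\lk(\sigma,X)$ for links, $*$ for joins, and $X-\delta$ for the full subcomplex of $X$ spanned by the vertices outside $\delta$. A complex is \emph{flag} if every finite set of pairwise adjacent vertices is a simplex. It is \emph{$5$-large} if it is flag and all its $4$-cycles have diagonals. Both properties pass to full subcomplexes and to links.

An \emph{$n$-pseudomanifold}, $n\geq1$, is a finite connected pure $n$-dimensional complex in which every $(n-1)$-simplex lies in exactly two $n$-simplices, and every simplex of codimension at least two has connected link. So our pseudomanifolds are closed and normal. A pseudomanifold is \emph{orientable} if the sum of its $n$-simplices, suitably oriented, is a cycle. This \emph{fundamental cycle} is unique up to sign, and it induces fundamental cycles on links. Being a pseudomanifold, orientability, and nonsingularity in codimension $c$ are preserved by subdivision.

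\subsection{Balls and spheres}

We use standard facts on regular neighbourhoods from \cite[Chapter 3]{RS}.

\begin{lem}[Deleting a simplex]
\label{delete}
Let $Z$ be a flag PL $m$-sphere and $\delta$ a nonempty simplex of $Z$. Then $Z-\delta$ is a PL $m$-ball with boundary $\bigcup_{v\in\delta}(\lk(v,Z)-\delta)$.
\end{lem}

\begin{proof}
We use induction on $m$, the case $m=0$ being clear. Let $\rho$ be a nonempty simplex of $Z-\delta$. By flagness, the vertices of $\delta$ lying in $\lk(\rho,Z)$ form a simplex $\delta_\rho$ of this link, and $\lk(\rho,Z-\delta)=\lk(\rho,Z)-\delta_\rho$. This is a sphere if $\delta_\rho=\emptyset$, and a ball otherwise. Hence $Z-\delta$ is a PL $m$-manifold with the stated boundary.

The derived neighbourhoods of $\delta$ and of $Z-\delta$ cover $Z$ and meet in their common boundary. The first is a ball, so the second is a ball too. The second is obtained from the codimension zero submanifold $Z-\delta$ by adding a collar.
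\end{proof}

\begin{lem}[Families of balls]
\label{balls}
Let $D_\alpha$ be subcomplexes of a complex, indexed by the simplices of a finite complex $\Lambda$, with $D_\alpha\cap D_\beta=D_{\alpha\cap\beta}$. Suppose that $D_\emptyset$ is a PL sphere and that, for $\alpha\neq\emptyset$, the complex $D_\alpha$ is a PL ball with boundary $\bigcup_{\beta\subsetneq\alpha}D_\beta$. Then there is a PL homeomorphism $\bigcup_\alpha D_\alpha\to D_\emptyset*\Lambda$ taking each $D_\alpha$ onto $D_\emptyset*\alpha$.
\end{lem}

\begin{proof}
Define it on $D_\alpha$ by induction on $|\alpha|$. A PL homeomorphism between the boundaries of two PL balls extends over the balls.
\end{proof}

\subsection{Coxeter groups}

Our reference is \cite{Dav}. Let $(W,S)$ be a Coxeter system. A subset of $S$ is \emph{spherical} if it generates a finite group. The spherical subsets are the simplices of the \emph{nerve} $L$. In the \emph{diagram} of a subset of $S$, two generators are joined when they do not commute. Every flag complex is the nerve of a right-angled Coxeter group.

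\begin{tw}[Moussong \cite{M}]
\label{mous}
For finite $S$, the group $W$ is Gromov hyperbolic if and only if $S$ has no irreducible affine subset with at least three elements, and no two disjoint commuting non-spherical subsets. In the right-angled case this means that $L$ is $5$-large.
\end{tw}

A minimal non-spherical subset has connected diagram, and is affine or of Lann\'er type \cite[Section 6.9]{Dav}. So, if $W$ is hyperbolic, it has at most five elements. Each component of the diagram of a spherical subset is a tree with at most three leaves. Finally, if $\dim L=n$ and $H^n(L;\mathbb Z)\neq0$, with $n\geq 1$, then $\vcd W=n+1$ by \cite[Corollary 8.5.5]{Dav}.

\subsection{Dehn fillings}

By \emph{virtually special} we mean virtually compact special. Such groups are residually finite. Hyperbolic Coxeter groups are virtually special \cite{HW}.

Let $E$ be a hyperbolic group. Let $P$ be an infinite quasiconvex subgroup that is \emph{almost malnormal}, i.e.\ $P\cap gPg^{-1}$ is finite for all $g\notin P$. Given a normal subgroup $N$ of $P$, we use bars for images in $\ov E=E/\ncl{N}$.

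\begin{tw}[Malnormal Special Quotient Theorem \cite{W,AGM}]
\label{msqt}
Suppose that $E$ is virtually special. Then $P$ has a finite index subgroup $\dot P$ such that $\ov E$ is hyperbolic and virtually special for every finite index normal subgroup $N$ of $P$ contained in $\dot P$.
\end{tw}

\begin{tw}[{Groves--Manning \cite[Section 6]{GM}}]
\label{gm}
Let $H_1,\ldots,H_m$ be quasiconvex subgroups of $E$ such that each $H_i\cap gPg^{-1}$ is finite or has finite index in $gPg^{-1}$. Let $p_i\in E$ and $S_i\subseteq H_i$ satisfy
\[
1\notin p_1(H_1\setminus S_1)\cdots p_m(H_m\setminus S_m).
\]
Then there is a finite set $\Phi\subseteq P\setminus\{1\}$ with the following property. If $N\cap \Phi=\emptyset$, and $gNg^{-1}\subseteq H_i$ whenever $H_i\cap gPg^{-1}$ is infinite, then
\[
1\notin \ov p_1(\ov H_1\setminus \ov S_1)\cdots \ov p_m(\ov H_m\setminus \ov S_m).
\]
\end{tw}

In \cite{GM} this is proved for full relatively quasiconvex subgroups of relatively hyperbolic groups. The statement above is a special case, because $E$ is hyperbolic relative to $P$ \cite[Theorem 7.11]{Bo} and quasiconvex subgroups are relatively quasiconvex \cite[Theorem 1.5]{Hr}.

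\section{Finite quotients of $\{3,\ldots,3,5\}$}
\label{quot}

In this section we carry out Step 1.

\begin{tw}
\label{Q}
For every $n\geq3$ there is a $5$-large orientable $n$-pseudomanifold $Q$ in which the link of every simplex with $n-3$ vertices is the boundary of the $600$-cell.
\end{tw}

Fix $n\geq3$. Let $A$ be the Coxeter group with generators $s_0,\ldots,s_n$, in which $s_is_{i+1}$ has order $3$ for $i\leq n-2$, the product $s_{n-1}s_n$ has order $5$, and all other pairs of generators commute. In a quotient $G$ of $A$ we keep the names of the generators and put
\[
G_k=\langle s_k,\ldots,s_n\rangle\quad(0\leq k\leq n),\qquad G_{n+1}=1.
\]
We also put $T_k=G_{k+2}s_{k+1}G_{k+2}$ for $k\leq n-2$, and $T_{n-1}=\emptyset$. The subgroup $A_{n-3}$ is the symmetry group of the $600$-cell.

\begin{de}[Admissible quotient]
\label{adm}
A quotient $G$ of $A$ is \emph{admissible} if the sign character $s_i\mapsto-1$ factors through $G$, the map $A_{n-3}\to G$ is injective, and the following hold for all $0\leq k\leq n-1$ and $t\in G_{k+1}$.
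\begin{enumerate}
\item[(a)] $s_k\notin G_{k+1}$.
\item[(b)] If $s_kts_k\in G_{k+1}$, then $t\in G_{k+2}$.
\item[(c)] If $s_kts_k\in G_{k+1}s_kG_{k+1}$, then $t\in T_k$.
\end{enumerate}
\end{de}

The converses of (b) and (c) hold in every quotient. Indeed, $s_k$ commutes with $G_{k+2}$, and $s_ks_{k+1}s_k=s_{k+1}s_ks_{k+1}$ for $k\leq n-2$.

\begin{lem}
\label{Aadm}
The group $A$ is admissible.
\end{lem}

\begin{proof}
Only (b) and (c) need an argument. They depend only on the double coset $A_{k+2}tA_{k+2}$, so we may take $t$ shortest in it. If $t=1$, or if $t=s_{k+1}$ and $k\leq n-2$, they follow from (a).

In the remaining cases consider the words $s_k\mathbf t s_k$, where $\mathbf t$ is a reduced word for $t$. Each $\mathbf t$ begins and ends with $s_{k+1}$ and does not contain $s_k$. So no cancellation is possible, and no braid move involves either letter $s_k$. By Tits' solution of the word problem \cite[Section 3.4]{Dav}, these are all the reduced words for $s_kts_k$. They contain $s_k$ twice. By the deletion condition, every element of $A_{k+1}\cup A_{k+1}s_kA_{k+1}$ has a reduced word containing $s_k$ at most once. So the hypotheses of (b) and (c) fail.
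\end{proof}

Let $G$ be admissible. For $k<n$ let $\Gamma_k$ be the graph with vertex set $G_k/G_{k+1}$ in which $gG_{k+1}$ and $hG_{k+1}$ are adjacent when $g^{-1}h\in G_{k+1}s_kG_{k+1}$. It is connected, and by (a) it has no loops. Let $\Gamma_n$ be the two-point set $G_n/G_{n+1}$, without edges. Let $Q(G)$ be the flag complex of $\Gamma_0$. Put
\[
v_0=G_1,\qquad v_k=s_{k-1}v_{k-1}\quad(1\leq k\leq n),\qquad \sigma_k=\{v_0,\ldots,v_{k-1}\}\quad(0\leq k\leq n+1).
\]

\begin{lem}[Links in $Q(G)$]
\label{links}
The complex $Q(G)$ is pure of dimension $n$. The group $G$ acts transitively on its ordered simplices with $k$ vertices, and $G_k$ is the pointwise stabilizer of the simplex $\sigma_k$. If $G$ is finite, then $Q(G)$ is an orientable pseudomanifold in which the link of every simplex with $n-3$ vertices is the boundary of the $600$-cell.
\end{lem}

\begin{proof}
For $k<n$, the neighbours of the vertex $G_{k+1}$ in $\Gamma_k$ are the cosets $ts_kG_{k+1}$ with $t\in G_{k+1}$. By (b), (c) and their converses, the map $tG_{k+2}\mapsto ts_kG_{k+1}$ is a $G_{k+1}$-equivariant isomorphism of $\Gamma_{k+1}$ onto the graph induced on these neighbours. By induction on $k$, the group $G_k$ is the pointwise stabilizer of $\sigma_k$, and $gG_{k+1}\mapsto gv_k$ identifies the flag complex of $\Gamma_k$ with $\lk(\sigma_k,Q(G))$. Since $G_{n-3}=A_{n-3}$, the graph $\Gamma_{n-3}$ is the $1$-skeleton of the $600$-cell, whose boundary is flag. This proves everything except orientability.

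The group $G$ acts simply transitively on ordered $n$-simplices. For $i<n$, the generator $s_i$ exchanges $v_i$ and $v_{i+1}$. It fixes the other $v_j$: for $j<i$ because $s_i\in G_i$, and for $j>i+1$ by the braid relation. The generator $s_n$ fixes $\sigma_n$ pointwise and exchanges the two $n$-simplices containing it. So, for finite $G$, the orientations $\operatorname{sign}(g)[gv_0,\ldots,gv_n]$ are well defined and give a fundamental cycle.
\end{proof}

To control squares we use a larger group. Let $W$ be the right-angled Coxeter group with nerve $Q(G)$, possibly infinitely generated, and put $\wh G=W\rtimes G$. Writing $r$ for the generator $v_0$ of $W$, we have
\begin{equation}
\label{pres}
\wh G=\langle\, G,\ r\mid r^2,\ (rs_0)^4,\ (rs_1)^2,\ldots,(rs_n)^2\,\rangle.
\end{equation}

\begin{prop}[Inductive step]
\label{fill}
Let $G$ be admissible, with $\wh G$ hyperbolic and virtually special. Suppose that $G_k$ is infinite and $G_{k+1}$ is finite. Then $G$ has an admissible quotient $G'$ such that $G'_k$ is finite and $\wh{G'}$ is hyperbolic and virtually special.
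\end{prop}

\begin{proof}
The group $\wh G$ acts on the set $W=\wh G/G$, with $W$ acting by left translations and $G$ by automorphisms. Let $W_j$ be the finite subgroup of $W$ generated by $\sigma_j$. Its pointwise stabilizer in $\wh G$ is $G_j$. The subgroup $G$ is a retract of $\wh G$, hence quasiconvex. Each $G_j$ is an intersection of finitely many conjugates of $G$, hence quasiconvex too.

We claim that \emph{the fixed set of every infinite subgroup $H$ of $G_k$ is $W_k$}. Suppose that $H$ fixes $w\notin W_k$. Then $H$ permutes the finitely many generators occurring in a reduced word for $w$. So an infinite subgroup $H'$ of $H$ fixes a vertex $u\notin\sigma_k$ of $Q(G)$. If $\sigma_k\cup\{u\}$ is a simplex, then $H'$ is conjugate into the finite group $G_{k+1}$, which is impossible. Otherwise $u$ is not adjacent to some $v\in\sigma_k$. Then $uv$ has infinite order, $H'$ centralizes it, and $H'\cap\langle uv\rangle=1$. This is also impossible, since an infinite cyclic subgroup of a hyperbolic group has finite index in its centralizer. The claim follows.

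Let $P$ be the setwise stabilizer of $W_k$ in $\wh G$. It contains $G_k$ with finite index, so it is quasiconvex. If $P\cap gPg^{-1}$ is infinite, then so is $G_k\cap gG_kg^{-1}$. By the claim, the fixed set of this group equals both $W_k$ and $gW_k$, so $g\in P$. Thus $P$ is almost malnormal. Similarly, if $G_j\cap gPg^{-1}$ is infinite, then the claim gives $W_j\subseteq gW_k$, and therefore
\begin{equation}
\label{full}
gG_kg^{-1}\subseteq G_j.
\end{equation}

Apart from the condition on the sign character, admissibility of $G$ consists of the following finitely many statements, where $a\in A_{n-3}\setminus\{1\}$ and $0\leq j\leq n-1$:
\begin{gather*}
1\notin aG_{n+1},\qquad 1\notin s_jG_{j+1},\qquad 1\notin s_j(G_{j+1}\setminus G_{j+2})s_jG_{j+1},\\
1\notin s_j(G_{j+1}\setminus T_j)s_jG_{j+1}s_jG_{j+1}.
\end{gather*}
By \eqref{full}, Theorem \ref{gm} applies to each of them, with $E=\wh G$. Let $\Phi$ be the union of the resulting finite sets, and let $\dot P$ be given by Theorem \ref{msqt}. Since $P$ is residually finite, it has a finite index normal subgroup $N$ that misses $\Phi$ and lies in $\dot P\cap G_k\cap\ker(\operatorname{sign})$. By \eqref{full}, $N$ satisfies the remaining hypothesis of Theorem \ref{gm}.

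Let $G'$ be the quotient of $G$ by the normal closure of $N$ in $G$. The group $\wh G/\ncl{N}$ has the presentation \eqref{pres} with $G'$ in place of $G$. It retracts onto $G'$, so $G'$ is the image of $G$ in it. Hence $G'$ is admissible by Theorem \ref{gm}, and $\wh{G'}=\wh G/\ncl{N}$ is hyperbolic and virtually special by Theorem \ref{msqt}. Finally, $G'_k$ is a quotient of the finite group $G_k/N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Q}]
By \eqref{pres}, $\wh A$ is the Coxeter group whose diagram is a path with labels $4,3,\ldots,3,5$. Every non-spherical subdiagram contains the edge labelled $5$. So $\wh A$ is hyperbolic by Theorem \ref{mous}, and hence virtually special. Starting from $A$ and applying Proposition \ref{fill} at most $n-3$ times, we reach a finite admissible group $G$ with $\wh G$ hyperbolic. The right-angled Coxeter group with nerve $Q=Q(G)$ has finite index in $\wh G$, so $Q$ is $5$-large by Theorem \ref{mous}. The other properties are given by Lemma \ref{links}.
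\end{proof}

\section{The basic construction}
\label{basic}

\subsection{Blocks}

Let $Q$ be as in Theorem \ref{Q}, and fix an $n$-simplex $\Delta=\{v_0,\ldots,v_n\}$ of $Q$. The \emph{type} $t(x)$ of a vertex $x$ of $Q-\Delta$ is the set of vertices of $\Delta$ not adjacent to $x$. It is nonempty, because $Q$ is flag and $n$-dimensional. The type $t(\rho)$ of a simplex is the union of the types of its vertices.

\begin{de}[Block]
For $I\subseteq\Delta$, the \emph{block} $B_I$ is the full subcomplex of $Q-\Delta$ spanned by the vertices $x$ with $t(x)\subseteq I$. Equivalently, $B_I=\lk(\Delta\setminus I,Q)-I$.
\end{de}

\begin{lem}[Types]
\label{types}
Let $x,y,z$ be distinct vertices of $Q-\Delta$.
\begin{enumerate}
\item If $x$ and $y$ are adjacent, then one of $t(x)$, $t(y)$ contains the other.
\item If $y$ is adjacent to $x$ and $z$, and $x$ is not adjacent to $z$, then $t(y)\subseteq t(x)\cup t(z)$.
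\end{enumerate}
\end{lem}

\begin{proof}
In (1), vertices $u\in t(x)\setminus t(y)$ and $v\in t(y)\setminus t(x)$ would give a $4$-cycle $(x,y,u,v)$ without a diagonal. In (2), a vertex $v\in t(y)\setminus(t(x)\cup t(z))$ would give such a cycle $(x,y,z,v)$.
\end{proof}

\begin{lem}[Links in blocks]
\label{blocks}
Let $\rho$ be a simplex of $B_I$, possibly empty. Put $J=t(\rho)$, $m=|I|-|\rho|-1$ and $D=\lk(\rho,B_I)$. Then $D$ is pure of dimension $m$.
\begin{enumerate}
\item If $I=J$, then $D$ is a link in $Q$. In particular it is connected for $m\geq1$, and a PL sphere for $m\leq3$.
\item If $I\neq J$, then $D$ is nonempty and connected. For $m\leq3$ it is a PL ball with boundary $\bigcup_{J\subseteq I'\subsetneq I}\lk(\rho,B_{I'})$.
\end{enumerate}
\end{lem}

\begin{proof}
The complex $Z=\lk(\rho\cup(\Delta\setminus I),Q)$ has dimension $m$. The vertices of $\Delta$ lying in $Z$ form the simplex $\delta=I\setminus J$, and $D=Z-\delta$. This gives (1) and, by Lemma \ref{delete}, gives (2) for $m\leq3$.

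That $Z-\delta$ is nonempty and connected, for any $m$-dimensional link $Z$ in $Q$ with $m>3$ and any simplex $\delta$ of $Z$, follows by induction on $m$. Delete the vertices of $\delta$ one at a time. When $v$ is deleted, its link has the form $\lk(v,Z)-\delta'$, so it is nonempty and connected. Deleting such a vertex preserves connectedness.

In particular, $\rho$ is not maximal in $B_I$ when $|\rho|<|I|$. So $B_I$ is pure of dimension $|I|-1$, and $D$ is pure of dimension $m$.
\end{proof}

\begin{lem}[Orientations of blocks]
\label{chains}
There is a chain map $I\mapsto z_I$ from the augmented chain complex of $\Delta$ to that of $Q-\Delta$, equal to the identity in degree $-1$, such that $z_I$ is the sum of all top-dimensional simplices of $B_I$, suitably oriented.
\end{lem}

\begin{proof}
Let $z_I$ be the part lying in $B_I$ of a fundamental cycle of $\lk(\Delta\setminus I,Q)$. For $v\in I$, the simplices of this cycle that meet $I$ exactly in $v$ add up to $\pm v*z_{I\setminus v}$. Hence $\partial z_I=\sum_{v\in I}\epsilon_vz_{I\setminus v}$, with $\epsilon_v=\pm1$. Suppose that the signs of the $z_J$ with $|J|<|I|$ have been chosen so as to give a chain map. These $z_J$ are linearly independent, so $\sum_v\epsilon_v(I\setminus v)$ is a cycle. It therefore equals $\pm\partial I$, and we choose the sign of $z_I$ accordingly.
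\end{proof}

\subsection{Replacing simplices by blocks}

\begin{tw}[Relative hyperbolization]
\label{hyp}
Let $K$ be a finite simplicial complex and let $X$ be a full $5$-large subcomplex, possibly empty. There is a finite $5$-large complex $K^\#$ of the same dimension as $K$, containing $X$ as a full subcomplex, with the following properties.
\begin{enumerate}
\item There is a map $f\colon K^\#\to K$, equal to the identity on $X$, that induces a split injection on cohomology with any coefficient group.
\item If $K$ is a pseudomanifold nonsingular in codimension $4$, then so is $K^\#$. If moreover $K$ is orientable, then so is $K^\#$.
\item If $\dim K\leq3$, then $K^\#$ is PL homeomorphic to $K$.
\end{enumerate}
\end{tw}

We first define $K^\#$. Take $Q$ of dimension $\max\{3,\dim K\}$. Let $C$ be the complex whose vertices are the simplices of $K$ not in $X$, and whose simplices are the chains of such simplices. Let $K'$ be the barycentric subdivision of $K$ relative to $X$. Its simplices are the sets $\sigma\cup\gamma$, where $\sigma\in X$, $\gamma\in C$, and $\sigma$ is contained in every member of $\gamma$.

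Colour a vertex $\tau$ of $C$ by $c(\tau)=v_{\dim\tau}$. This colouring is injective on each simplex. Consider the pairs $(\gamma,x)$, where $\gamma\in C$ and $x$ is a vertex of $Q-\Delta$ with $t(x)=c(\gamma)$. For fixed $\gamma$, the pairs $(\gamma',x)$ with $\gamma'\subseteq\gamma$ correspond bijectively to the vertices $x$ of $B_{c(\gamma)}$. Let $B_\gamma$ be the copy of $B_{c(\gamma)}$ on these pairs. Then $B_\gamma\cap B_{\gamma'}=B_{\gamma\cap\gamma'}$. Put
\[
K^\#=\bigcup_{\sigma\cup\gamma\in K'}\sigma*B_\gamma .
\]
This complex has the dimension of $K$, and it contains $X$ and all $B_\gamma$ as full subcomplexes.

For $\gamma\neq\emptyset$, let $a(\gamma)$ be the set of vertices of $X$ lying in every member of $\gamma$. It is a simplex of $X$, because $X$ is full in $K$. By the definition and Lemma \ref{types}(1), the edges of $K^\#$ outside $X$ are as follows.
\begin{itemize}
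\item A vertex $u$ of $X$ is adjacent to $(\gamma,x)$ if and only if $u\in a(\gamma)$.
\item Vertices $(\gamma,x)$ and $(\gamma',x')$ are adjacent if and only if $x$ is adjacent to $x'$ and one of $\gamma,\gamma'$ contains the other.
\end{itemize}

\begin{lem}
\label{large}
The complex $K^\#$ is $5$-large.
\end{lem}

\begin{proof}
A set of pairwise adjacent vertices consists of a simplex $\sigma$ of $X$ and of pairs $(\gamma_i,x_i)$, where the $\gamma_i$ are totally ordered by inclusion. If there are such pairs, let $\gamma$ be the largest $\gamma_i$. Then $\sigma\subseteq a(\gamma)$ and the set is a simplex of $\sigma*B_\gamma$. So $K^\#$ is flag.

Suppose that $(y_1,y_2,y_3,y_4)$ is a $4$-cycle without a diagonal. Write $y_i=(\gamma_i,x_i)$ when $y_i\notin X$. If three consecutive vertices $y_{i-1},y_i,y_{i+1}$ lie outside $X$, then
\begin{equation}
\label{conv}
\gamma_i\subseteq\gamma_{i-1}\cup\gamma_{i+1}.
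\end{equation}
This is clear if $\gamma_i$ is contained in $\gamma_{i-1}$ or in $\gamma_{i+1}$. Otherwise it contains both, the three vertices lie in $B_{\gamma_i}$, and \eqref{conv} follows from Lemma \ref{types}(2).

The cycle does not lie in $X$. Since each $a(\gamma)$ is a simplex, it follows that two opposite vertices cannot both lie in $X$. Up to symmetry, three cases remain.
\medskip

\noindent{\bf Case 1.} Only $y_1$ and $y_2$ lie in $X$. Then $y_2\in a(\gamma_3)$ and $y_1\in a(\gamma_4)$. One of these two sets contains the other, which gives a diagonal.
\medskip

\noindent{\bf Case 2.} Only $y_1$ lies in $X$. Then $y_1$ lies in every member of $\gamma_2\cup\gamma_4$. By \eqref{conv}, $y_1\in a(\gamma_3)$, which gives a diagonal.
\medskip

\noindent{\bf Case 3.} No $y_i$ lies in $X$. We may assume that $\gamma_1$ has the largest cardinality. Then it contains $\gamma_2$ and $\gamma_4$, and by \eqref{conv} also $\gamma_3$. So the cycle lies in the $5$-large complex $B_{\gamma_1}$, a contradiction.
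\end{proof}

\begin{proof}[Proof of Theorem \ref{hyp}]
Let $f$ be affine on simplices, fix the vertices of $X$, and send $(\gamma,x)$ to the barycentre of $\gamma$. It maps $\sigma*B_\gamma$ into the simplex $\sigma\cup\gamma$ of $K'$. Let $z_\gamma$ be the copy of $z_{c(\gamma)}$ in $B_\gamma$. By Lemma \ref{chains}, the formula $\varphi(\sigma*\gamma)=\sigma*z_\gamma$ defines an augmentation preserving chain map from $K'$ to $K^\#$. By the acyclic carrier theorem, $\varphi^*f^*$ is the identity on cohomology. This proves (1).

Now take a simplex $\sigma\cup\rho$ of $K^\#$, possibly empty, with $\sigma\in X$ and $\rho$ disjoint from $X$. Let $\gamma$ be the smallest simplex of $C$ with $\rho\in B_\gamma$, and put $\Lambda=\lk(\sigma\cup\gamma,K')$. Then the link of $\sigma\cup\rho$ in $K^\#$ is
\begin{equation}
\label{link}
Y=\bigcup_{\sigma'\cup\gamma'\in\Lambda}\sigma'*D_{\gamma'},\qquad\text{where }D_{\gamma'}=\lk(\rho,B_{\gamma\cup\gamma'}).
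\end{equation}
By Lemma \ref{blocks}, $D_{\gamma'}$ is pure of dimension $\dim D_\emptyset+|\gamma'|$. So $\dim Y=\dim(D_\emptyset*\Lambda)$, and $Y$ is pure if $\Lambda$ is.

Suppose that $\dim Y\leq3$. By Lemma \ref{blocks}, the complexes $D_{\gamma'}$ with $\gamma'\in\Lambda\cap C$ satisfy the hypotheses of Lemma \ref{balls}. Extend the resulting homeomorphism over the joins in \eqref{link}. We find that $Y$ is PL homeomorphic to $D_\emptyset*\Lambda$, where $D_\emptyset$ is a PL sphere. For the empty simplex this is (3).

Finally, let $K$, and hence $K'$, be a pseudomanifold nonsingular in codimension $4$. Then $K^\#$ is pure. If $\sigma\cup\rho\neq\emptyset$ and $\dim Y\leq3$, then $\Lambda$ is a PL sphere, and so is $Y$. It remains to see that $Y$ is connected when $\dim Y\geq1$. If $\Lambda$ is empty, then $Y=D_\emptyset$ is a link in $Q$. Otherwise $Y$ is the union of the terms of \eqref{link} indexed by nonempty simplices of $\Lambda$, and these terms are nonempty and connected. If $D_\emptyset$ is nonempty, they all contain it. If $D_\emptyset$ is empty, then $\dim\Lambda\geq1$, so $\Lambda$ is connected. In both cases $Y$ is connected. If $K$ is orientable, then $\varphi$ sends a fundamental cycle of $K'$ to a fundamental cycle of $K^\#$. This proves (2).
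\end{proof}

As a first application we sharpen the inductive step of \cite{O}.

\begin{cor}
\label{step}
Every nonempty finite $5$-large complex $X$ is the link of a vertex in a finite $5$-large complex $X'$ of dimension $\dim X+1$ such that $\widetilde H^i(X;R)$ is a direct summand of $H^{i+1}(X';R)$, for all $i$ and all abelian groups $R$.
\end{cor}

\begin{proof}
Apply Theorem \ref{hyp} to the suspension of $X$, relative to one of its two cones. The apex of this cone lies in no $a(\gamma)$, so its link remains $X$.
\end{proof}

\subsection{The ambient pseudomanifold}

The next lemma involves no curvature condition. For $n\geq 2\dim X+1$ one can take for $K$ the boundary of a cyclic polytope, subdivided relative to $X$. For a related embedding theorem see \cite{JSch}.

\begin{lem}
\label{ambient}
Let $X$ be a nonempty finite complex and let $n\geq\dim X+2$. Then $X$ is a full subcomplex of an orientable $n$-pseudomanifold $K$ that is nonsingular in codimension $4$.
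\end{lem}

\begin{proof}
Call a finite pure complex \emph{good} if the link of each nonempty simplex is a PL sphere or ball when its dimension is at most $3$, and is connected when its dimension is positive. The \emph{boundary} of a good complex is the union of the codimension one simplices whose link is a point.

We construct complexes $R_\sigma$, disjoint from $X$, for the simplices $\sigma\in X$ in order of decreasing dimension, ending with $\sigma=\emptyset$. Put $m=n-|\sigma|\geq1$ and
\[
N_\sigma=\bigcup_{\tau\supsetneq\sigma}(\tau\setminus\sigma)*R_\tau,\qquad L_\sigma=N_\sigma\cup R_\sigma .
\]
Then $\lk(v,L_\sigma)=L_{\sigma\cup v}$ for each vertex $v$ of $\lk(\sigma,X)$. We require the following.
\begin{enumerate}
\item[(i)] $R_\sigma$ is good and $m$-dimensional. Its boundary is the full subcomplex $\bigcup_{\tau\supsetneq\sigma}R_\tau$, and its other vertices are new.
\item[(ii)] $L_\sigma$ is an $m$-pseudomanifold nonsingular in codimension $4$. It is a PL sphere if $m\leq3$.
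\item[(iii)] $L_\sigma$ has an orientation, alternating in the ordering of $\sigma$, that induces on each $L_{\sigma\cup v}$ its orientation for the ordering $(\sigma,v)$.
\end{enumerate}
The complex $K=L_\emptyset$ is then as required.

Suppose that $R_\tau$ is constructed for all $\tau\supsetneq\sigma$. We first check that $N_\sigma$ is good. Links of simplices meeting $X$ are given by (ii). Any other nonempty simplex $\rho$ lies in the interior of a unique $R_\tau$. With $\alpha=\tau\setminus\sigma$, its link is
\[
\bigcup_{\beta\subsetneq\alpha}(\alpha\setminus\beta)*D_\beta,\qquad\text{where }D_\beta=\lk(\rho,R_{\tau\setminus\beta}).
\]
It is connected, since it contains the simplex $\alpha$ and each term is a cone with apex in $\alpha$. Suppose that its dimension is at most $3$. By (i) and Lemma \ref{balls}, it is PL homeomorphic to the join of the sphere $D_\emptyset$ with $\bigcup_{\beta\subsetneq\alpha}(\alpha\setminus\beta)*\beta^*$, where $\beta^*$ denotes the face of a disjoint copy $\alpha^*$ of $\alpha$ corresponding to $\beta$. The second factor is the boundary of a cross-polytope with the facet $\alpha^*$ removed, so the link is a ball. Thus $N_\sigma$ is good, with boundary $\bigcup_{\tau\supsetneq\sigma}R_\tau$. By (iii), the orientations of the cones $v*L_{\sigma\cup v}$ agree on their overlaps, so they orient $N_\sigma$.

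Let $m\leq3$. Then $N_\sigma$ is a compact oriented PL manifold. Its boundary and $\lk(\sigma,X)$ are complementary full subcomplexes. So, up to a collar, $N_\sigma$ is a regular neighbourhood of $\lk(\sigma,X)$, which has dimension at most $m-2$. Hence $N_\sigma$ is empty, or a disjoint union of discs, or a disjoint union of orientable handlebodies. Embed it in $S^m$ preserving orientation. Let $R_\sigma$ be the closure of the complement, triangulated so as to contain $\partial N_\sigma$ as a full subcomplex.

Let $m\geq4$. Take a second copy of $N_\sigma$, with the opposite orientation and the same boundary. Let $R_\sigma$ be the oriented connected sum of an $m$-sphere with all components of this copy, the sums being formed inside open $m$-simplices. Then $L_\sigma$ is obtained from the double of $N_\sigma$ and a sphere by connected sums, and it is connected. In both cases (i)--(iii) hold.
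\end{proof}

We can now prove the first part of Main Theorem.

\begin{tw}
\label{maint}
Let $X$ be a nonempty finite $5$-large complex and let $n\geq\dim X+2$. Then $X$ is a full subcomplex of a $5$-large orientable $n$-pseudomanifold $X'$ that is nonsingular in codimension $4$. The right-angled Coxeter group $W'$ with nerve $X'$ is Gromov hyperbolic, satisfies $\vcd W'=n+1$, and contains the right-angled Coxeter group with nerve $X$ as a special subgroup.
\end{tw}

\begin{proof}
Take $K$ from Lemma \ref{ambient}, and let $X'=K^\#$ be given by Theorem \ref{hyp}. The group $W'$ is hyperbolic by Theorem \ref{mous}. Since $\dim X'=n$ and $H^n(X';\mathbb Z)=\mathbb Z$, we have $\vcd W'=n+1$. The last assertion holds because $X$ is full in $X'$.
\end{proof}

\section{Singularities in codimension five}
\label{opt}

In this section Coxeter groups need not be right-angled. We prove the second part of Main Theorem in a stronger, homological form.

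\begin{tw}
\label{bound}
There is a constant $n_0$ with the following property. Let $L$ be the nerve of a Gromov hyperbolic Coxeter group. Suppose that $L$ is pure of dimension $n\geq5$ and that, for $1\leq k\leq5$, the link of each simplex of codimension $k$ has the rational homology of $S^{k-1}$. Then $n\leq n_0$.
\end{tw}

The idea is that for large $n$ most $3$-dimensional links have at most $600$ tetrahedra, and that this contradicts Euler's formula for the $4$-dimensional links.

Let $L$ be as in the theorem. Its links of dimensions $1$ to $4$ are pseudomanifolds, and those of dimension $1$ are cycles. Let $\Omega$ be the set of ordered $n$-simplices of $L$. For $\omega=(x_0,\ldots,x_n)\in\Omega$, let $m_k(\omega)$ be the number of $n$-simplices containing $\{x_k,\ldots,x_n\}$. Let $a_k$ be the mean of $1/m_k$ over $\Omega$. If $\phi_k$ is the number of simplices of codimension $k$, then
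\[
a_k=\frac{\phi_k}{\binom{n+1}{k}\phi_0}.
\]
Let $\varepsilon$ and $\eta$ be the proportions of elements of $\Omega$ with $m_2\leq4$ and with $m_2\geq6$, respectively.

The first lemma is a form of Vinberg's count \cite{V}, which was adapted to Gromov hyperbolic groups in \cite{JS1}.

\begin{lem}[Short cycles are rare]
\label{short}
We have $\varepsilon\leq84/n$.
\end{lem}

\begin{proof}
Let $\sigma$ be a simplex of codimension two whose link has length $3$ or $4$. We claim that the link has an edge $\{a,b\}$ such that $a$ and $b$ are at distance at most $7$ in the diagram of $\sigma\cup\{a,b\}$.

If the link is a cycle $(a,b,c)$, take a minimal non-spherical subset $M$ of $\sigma\cup\{a,b,c\}$. It contains $a,b,c$, has at most five elements, and has connected diagram. A shortest path in $M$ between two of the vertices $a,b,c$ has its interior in $\sigma$, which proves the claim in this case.

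If the link is a cycle $(a,b,c,d)$, take minimal non-spherical subsets $M_1\subseteq\sigma\cup\{a,c\}$ and $M_2\subseteq\sigma\cup\{b,d\}$. They contain $\{a,c\}$ and $\{b,d\}$, respectively, and each has at most three further elements. By Theorem \ref{mous}, the diagram of $M_1\cup M_2$ is connected. A shortest path in it from $\{a,c\}$ to $\{b,d\}$ has at most six interior vertices, all in $\sigma$. This proves the claim.

In a spherical diagram, at most $21$ other vertices lie within distance $7$ of a given vertex. So there are at most $21(n+1)\phi_0/2$ simplices $\sigma$ as above. Each lies in at most four $n$-simplices. Hence $\varepsilon\leq42(n+1)/\binom{n+1}{2}=84/n$.
\end{proof}

\begin{lem}[Euler relations]
\label{euler}
We have $3a_4+\eta/6\leq2\varepsilon/3$.
\end{lem}

\begin{proof}
For $k=3$ and $k=5$, each simplex of codimension $k$ has a link of Euler characteristic $2$. Summing over these simplices gives
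\[
\sum_{j=0}^{k-1}(-1)^j\binom{n+1-j}{k-j}\phi_j=2\phi_k,\qquad\text{that is,}\qquad\sum_{j=0}^{k-1}(-1)^j\binom kj a_j=2a_k .
\]
Since $a_0=1$ and $a_1=1/2$, these relations read
\[
3a_2-\tfrac12=2a_3,\qquad 10a_2-10a_3+5a_4-\tfrac32=2a_5 .
\]
Eliminating $a_3$ gives $5a_2-1=5a_4-2a_5$. This is at least $3a_4$, because $m_5\geq m_4$. On the other hand, $5a_2-1$ is the mean of $5/m_2-1$, so it is at most $2\varepsilon/3-\eta/6$.
\end{proof}

\begin{lem}[Pentagonal links close up]
\label{close}
There is a constant $\kappa$, independent of $L$ and $n$, such that $600a_4\geq1-\kappa(\varepsilon+\eta)$.
\end{lem}

\begin{proof}
We define four involutions of $\Omega$. The involution $r_0$ replaces $x_0$ by the other vertex in the link of $\{x_1,\ldots,x_n\}$. For $i=1,2,3$, the involution $r_i$ exchanges $x_{i-1}$ and $x_i$. This gives an action of the Coxeter group $F=\langle r_0,r_1,r_2,r_3\rangle$ whose diagram is a path with labels $\infty,3,3$. The link of $\{x_4,\ldots,x_n\}$ is a $3$-pseudomanifold, so the orbit of $\omega$ corresponds to all ordered tetrahedra of this link. It has $24m_4(\omega)$ elements. If $m_2(\omega)=5$, then $(r_0r_1)^5$ fixes $\omega$.

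Let $F_0$ be the normal closure of $(r_0r_1)^5$ in $F$. Then $F/F_0$ is the symmetry group of the $600$-cell, of order $14400$. So $F_0$ is finitely generated, and hence is generated by finitely many conjugates $g_i^{-1}(r_0r_1)^5g_i$, $i=1,\ldots,\kappa$. These do not depend on $L$.

Each $g_i$ permutes $\Omega$. So the proportion of $\omega$ with $m_2(g_i\omega)=5$ for all $i$ is at least $1-\kappa(\varepsilon+\eta)$. Such an $\omega$ is fixed by $F_0$, and therefore $m_4(\omega)\leq14400/24=600$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bound}]
By Lemma \ref{euler}, $\eta\leq4\varepsilon$ and $600a_4\leq134\varepsilon$. Lemma \ref{close} then gives $1\leq(5\kappa+134)\varepsilon$. By Lemma \ref{short}, $n\leq84(5\kappa+134)$.
\end{proof}

\section{Final remarks}
\label{final}

\subsection{The range of dimensions}
\label{range}

For $d\geq2$, let $X$ be the join of a $(d-2)$-simplex $\sigma$ with the Petersen graph. It is $5$-large and $d$-dimensional. If $X$ were a subcomplex of a pseudomanifold of dimension $d$ or $d+1$, nonsingular in codimension $3$, then the link of $\sigma$ would be a circle or a $2$-sphere containing the Petersen graph. So the bound $n\geq\dim X+2$ in Theorem \ref{maint} cannot be lowered.

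\subsection{Davis complexes}

For $n\geq4$, the Davis complex of the group $W'$ in Theorem \ref{maint} is a CAT($-1$) cubical complex of dimension $n+1$ that is a PL manifold outside its $(n-4)$-skeleton. Taking for $X$ the boundary of the $600$-cell, we obtain such groups for all $n\geq5$ that contain a cocompact reflection group of $\mathbb H^4$. As in \cite[Section 5]{O}, they are not systolic.

\subsection{Constants}

We have not determined the least possible value of $n_0$. It is at least $7$, because of Bugaenko's cocompact reflection group of $\mathbb H^8$ \cite{Bu}. Also, since Step 1 uses Theorems \ref{msqt} and \ref{gm}, our proof gives no estimate for the number of vertices of $X'$.

\end{document}
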